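\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{BMR freeness via shortest paths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{complex reflection groups, braid groups, cyclotomic Hecke algebras,
BMR freeness conjecture, hyperplane arrangements, curve shortening}
\subjclass[2010]{Primary~20C08, Secondary~20F36, 20F55}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ARR}{\mathcal{A}}
\newcommand{\BAD}{\mathcal{B}}
\newcommand{\HE}{\mathcal{H}}
\newcommand{\arc}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\len}{\mathsf{len}}

\begin{document}

\begin{abstract}
We prove the Brou\'e-Malle-Rouquier (BMR) freeness for the Hecke algebras of
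$G_4,\dots,G_{22}$ without a computer and without separating cases.
A basis is given by the line segments joining a generic point to the points of a generic orbit.
The proof examines a shortest limit of counterexamples on the unit sphere,
and it applies to every complex reflection group.
\end{abstract}

\maketitle

\section{Introduction}
The Iwahori-Hecke algebra of a finite Coxeter group is spanned by reduced words,
because the defining relations allow every other word to be shortened.
Brou\'e, Malle and Rouquier~\cite{BMR} attached a braid group and a Hecke algebra $\HE(W)$
to each complex reflection group $W$, and conjectured that $\HE(W)$ is free of rank $|W|$
over its ring of parameters. They showed that it is enough to find a spanning set with $|W|$ elements.
With no good theory of reduced words at hand, finding such a set is the difficult part.

The conjecture was settled along the Shephard-Todd classification.
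The infinite series was treated in~\cite{AK,BM,Ari}, and most exceptional groups
by Marin, Marin-Pfeiffer and Chavli (see~\cite{Ma1,Ma2,MP,Cha} and the account in~\cite[\S2.2]{CCPP}).
Tsuchioka~\cite{Tsu} finished the last cases $G_{17},G_{18},G_{19}$
by a machine calculation with rewriting systems, which covers all of $G_4,\dots,G_{22}$.
Recently Chavli, Chlouveraki, Pfeiffer and Psaromiligkos~\cite{CCPP} gave another proof for the exceptional groups,
in which a program completes a coset table for each group.
For the groups of rank $2$ there is also a conceptual argument, valid in characteristic zero~\cite{ER2,Los,Eti}.
Over $\Z$, we know of no proof for $G_{17},G_{18},G_{19}$ that avoids a computer.
In this paper we give one.

For $4\leq n\leq 22$, let $H_n$ be the unital associative algebra with the generators and braid relations
of Table~\ref{tab} and, for each generator $g$, the further relation
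\[
g^{e_g}=a_{g,e_g-1}\,g^{e_g-1}+\cdots+a_{g,1}\,g+1 .
\]
The $a_{g,i}$ are indeterminates, subject only to $a_{g,i}=a_{h,i}$ when the table says $g\sim h$.
We list them as $a_1,\dots,a_\ell$ and take $\Z[a_1,\dots,a_\ell]$ as the base ring.

\begin{Thm}[{\cite[Theorem 1.1]{Tsu}}]\label{main}
Let $4\leq n\leq 22$. Then $H_n$ is a free $\Z[a_1,\dots,a_\ell]$-module, and its rank is $|G_n|$.
\end{Thm}

Our argument uses nothing specific to these groups, so we prove the general statement
and obtain Theorem~\ref{main} by specializing parameters. The terms below are defined in \S\ref{prelim}.

\begin{Thm}\label{general}
Let $W$ be a complex reflection group and let $(x,y)$ be a generic pair of points.
The braids defined by the line segments $[x,wy]$, $w\in W$, form a basis of the generic Hecke algebra $\HE(W)$.
\end{Thm}

We replace the length of a word by the length of a path on the unit sphere.
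Suppose that some paths lie outside the span of the segments, and take a shortest one among their uniform limits.
This limit may touch reflecting hyperplanes. If it has a corner at a point $p$,
induction applied to the stabilizer of $p$ removes the corner.
So we may assume that it follows a great circle. It cannot be longer than $\pi$, since it could then be shortened.
Hence it is the projection of one of the segments, which is absurd.

Besides elementary topology, we use the two facts recalled in \S\ref{facts}.
Both are as old as the conjecture, and both also underlie~\cite{Tsu}.

The closest earlier argument is that of Etingof and Rains~\cite[Theorem 2.3]{ER1},
who read a Hecke-type relation as a braid relation modulo shorter words.
In~\cite{ER2} they deduce from it that Hecke algebras of rank $2$ are finitely generated modules.
Replacing small pieces of a path by geodesics is Birkhoff's curve shortening~\cite{Bir},
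and the instability of long great arcs is classical (see~\cite[\S17]{Mil}).
Allcock and Basak~\cite{AB} shorten paths in hyperplane complements to find generators of braid-like groups.
Honda, Krutowski, Tian and Yuan~\cite{HKTY1,HKTY2} relate Hecke algebras to Morse theory of loop spaces and to Floer theory.
No result of the works in this paragraph is needed below.

\medskip

\noindent{\bf Notations and Conventions.}
Throughout, $V$ is a finite dimensional Hermitian space and $W$ is a finite subgroup of $U(V)$.
It need not be generated by reflections unless we say so.
A path is a continuous map defined on $[0,1]$, and homotopies of paths fix the end points.
The product $\gamma\delta$ means $\gamma$ followed by $\delta$.
(The other convention replaces each algebra by its opposite, which does not affect freeness.)
For $a,b\in V$, we write $[a,b]$ for the straight path from $a$ to $b$.
Finally, $k$ is a commutative ring and $A$ is an associative $k$-algebra, both with $1$.

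\begin{table}[ht]
\begin{tabular}{crlll}
$n$ & $|G_n|$ & $e_s,e_t\,(,e_u)$ & braid relations & conjugacy \\ \hline
4  & 24   & $3,3$   & $(\mathrm{b}_3)$ & $s\sim t$ \\
5  & 72   & $3,3$   & $(\mathrm{b}_4)$ & \\
6  & 48   & $3,2$   & $(\mathrm{b}_6)$ & \\
7  & 144  & $3,2,3$ & $tsu=sut=uts$ & \\ \hline
8  & 96   & $4,4$   & $(\mathrm{b}_3)$ & $s\sim t$ \\
9  & 192  & $4,2$   & $(\mathrm{b}_6)$ & \\
10 & 288  & $4,3$   & $(\mathrm{b}_4)$ & \\
11 & 576  & $3,2,4$ & $tsu=sut=uts$ & \\
12 & 48   & $2,2,2$ & $tsut=suts=utsu$ & $s\sim t\sim u$ \\
13 & 96   & $2,2,2$ & $tsuts=utsut$, $suts=utsu$ & $s\sim u$ \\
14 & 144  & $3,2$   & $(\mathrm{b}_8)$ & \\
15 & 288  & $2,2,3$ & $tsu=sut$, $utsus=tsusu$ & \\ \hline
16 & 600  & $5,5$   & $(\mathrm{b}_3)$ & $s\sim t$ \\
17 & 1200 & $5,2$   & $(\mathrm{b}_6)$ & \\
18 & 1800 & $3,5$   & $(\mathrm{b}_4)$ & \\
19 & 3600 & $2,3,5$ & $stu=tus=ust$ & \\
20 & 360  & $3,3$   & $(\mathrm{b}_5)$ & $s\sim t$ \\
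21 & 720  & $3,2$   & $(\mathrm{b}_{10})$ & \\
22 & 240  & $2,2,2$ & $tsuts=sutsu=utsut$ & $s\sim t\sim u$
\end{tabular}
\medskip
\caption{The presentations of \cite{BMR}, lettered as in \cite{Tsu}.
The generators are $s,t$ or $s,t,u$, and $(\mathrm{b}_m)$ is the relation
$sts\cdots=tst\cdots$ with $m$ letters on each side.}
\label{tab}
\end{table}

\section{Hecke algebras and paths}\label{prelim}

\subsection{Turns and braided reflections}
Let $\ARR$ be the set of complex linear hyperplanes $L\subset V$ whose pointwise stabilizer in $W$ is nontrivial.
This stabilizer is cyclic, of order $e_L$ say, and is generated by the element $s_L$
that acts on $L^\perp$ as $\exp(2\pi i/e_L)$.
Choose a linear form $f_L$ with kernel $L$, and put $X=V\setminus\bigcup_{L\in\ARR}L$.

\begin{Def}
Let $L\in\ARR$, $v'\in L$ and $0\ne v''\in L^\perp$.
Assume that the disc $\{v'+zv''\mid z\in\C,\ |z|\leq 1\}$ meets no member of $\ARR$ other than $L$.
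Then the path $t\mapsto v'+\exp(2\pi it/e_L)v''$ in $X$ is called a \emph{turn} around $L$.
\end{Def}

Suppose that $W$ is a complex reflection group. Then $X\to X/W$ is a covering,
and we indicate images in $X/W$ by a bar. The braid group is $B=\pi_1(X/W,q_0)$ for a base point $q_0$.
A (distinguished) \emph{braided reflection} around $L$ is the class of a loop $\delta\bar\sigma\delta^{-1}$,
where $\sigma$ is a turn around $L$ and $\delta$ is a path in $X/W$ from $q_0$ to $\bar\sigma(0)$.
Its conjugacy class depends only on the $W$-orbit of $L$.

Let $R=\Z[a_{L,i},a_{L,0}^{-1}\mid L\in\ARR,\ 0\leq i<e_L]$, where the indeterminate $a_{L,i}$
depends only on $i$ and the orbit of $L$.
The \emph{generic Hecke algebra} $\HE(W)$ is the quotient of the group algebra $RB$ by the relations
\[
g^{e_L}=a_{L,e_L-1}\,g^{e_L-1}+\cdots+a_{L,1}\,g+a_{L,0}
\]
for all $L\in\ARR$ and all braided reflections $g$ around $L$.

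\subsection{Two known facts}\label{facts}

\begin{Prop}[{\cite[proof of Theorem 4.24]{BMR}, \cite[Proposition 2.4(1)]{Ma1}}]\label{criterion}
Let $W$ be a complex reflection group.
If $|W|$ elements span $\HE(W)$ as an $R$-module, then they form a basis.
\end{Prop}

This is the lower bound on the size of $\HE(W)$ that comes from the monodromy of the
Knizhnik-Zamolodchikov connection. It does not provide a spanning set.
The second fact serves only to translate Theorem~\ref{general} into generators and relations.

\begin{Prop}[{\cite{Ban}, \cite[Theorem 2.27]{BMR}}]\label{presentation}
For $4\leq n\leq 22$, the braid group of $G_n$ is presented by the generators and braid relations of Table~\ref{tab}.
Each generator $g$ is a braided reflection around a hyperplane $L$ with $e_L=e_g$.
Every orbit of hyperplanes occurs in this way, and two distinct generators $g,h$ give the same orbit exactly when $g\sim h$.
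\end{Prop}

\subsection{Transports}
To pass to stabilizers, it is convenient to work without a base point.

\begin{Def}
A \emph{transport} for $W$ is a map $T$ from the set of paths in $X$ to $A^\times$ with the following properties.
\begin{enumerate}
\item[(T1)] $T(\gamma)$ depends only on the homotopy class of $\gamma$ in $X$, and
$T(\gamma\delta)=T(\gamma)T(\delta)$ whenever $\gamma\delta$ is defined.
\item[(T2)] $T(w\gamma)=T(\gamma)$ for all $w\in W$.
\item[(T3)] If $\sigma$ is a turn around $L$, then $T(\sigma)$ is a root of a monic polynomial over $k$
of degree $e_L$ whose constant term is a unit.
\end{enumerate}
\end{Def}

\begin{Ex}\label{universal}
Let $W$ be a complex reflection group, $k=R$ and $A=\HE(W)$.
For each $q\in X/W$ choose a path $\delta_q$ from $q_0$ to $q$.
A path $\gamma$ in $X$ then defines the braid $\delta_{\bar\gamma(0)}\,\bar\gamma\,\delta_{\bar\gamma(1)}^{-1}$.
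Let $T(\gamma)$ be its image in $\HE(W)$. Then $T$ is a transport.
\end{Ex}

\subsection{Generic pairs}

\begin{Def}
A pair $(x,y)\in V\times V$ is \emph{generic} if the complex numbers $f_L(x)$ and $f_L(wy)$
are linearly independent over $\R$ for all $L\in\ARR$ and $w\in W$.
\end{Def}

Two properties follow at once.
\begin{enumerate}
\item[(G1)] If $(x,y)$ is generic, then $\lambda x+\mu wy\in X$ for all $w\in W$ and
$(\lambda,\mu)\in\R^2\setminus\{(0,0)\}$. In particular, $[x,wy]$ is a path in $X$.
\item[(G2)] If one member of a pair is fixed in $X$, then the pair is generic as soon as
the other member avoids a certain finite union of real linear hyperplanes. In particular, generic pairs exist.
\end{enumerate}

\section{Proof of Theorem \ref{main}}

\subsection{A spanning set}

\begin{Prop}\label{span}
Let $T$ be a transport for a finite group $W\subset U(V)$, and let $(x,y)$ be generic.
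For every path $\gamma$ in $X$ from $x$ to a point of $Wy$, we have
\[
T(\gamma)\in\sum_{w\in W}k\,T([x,wy]).
\]
\end{Prop}

\begin{proof}[Proof of Theorems \ref{general} and \ref{main}, assuming Proposition \ref{span}]
Take $T$ as in Example~\ref{universal}.
By path lifting, every braid is defined by a path in $X$ from $x$ to a point of $Wy$.
So the $|W|$ elements $T([x,wy])$ span $\HE(W)$, and they form a basis by Proposition~\ref{criterion}.
This proves Theorem~\ref{general}.

Conjugate braided reflections give equivalent Hecke relations. Hence Proposition~\ref{presentation} shows that
$H_n=\HE(G_n)\otimes_R\Z[a_1,\dots,a_\ell]$, where each $a_{L,0}$ is sent to $1$
and the other $a_{L,i}$ to the corresponding $a_{g,i}$.
A basis remains a basis after base change, and Theorem~\ref{main} follows.
\end{proof}

We now prove Proposition~\ref{span}, for all $W$ and $T$, by induction on $|\ARR|$.
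If $\ARR=\emptyset$, then $X=V$ and every path is homotopic to a segment. So we assume $\ARR\ne\emptyset$.

\subsection{Reduction to the sphere}\label{sphere}
Let $V_1$ be the orthogonal complement of $\bigcap_{L\in\ARR}L$, and let $S$ be the unit sphere of $V_1$.
We write $d$ for the angular distance on $S$ and $\len$ for the length of a path. The group $W$ acts on $S$ by isometries.
For $a,b\in S$ with $b\ne-a$, let $\arc{a}{b}$ be the unique shortest path in $S$ from $a$ to $b$, run at constant speed.
We call it a \emph{short arc}. It depends continuously on $(a,b)$.

Define $\rho\colon X\to X\cap S$ by projecting orthogonally to $V_1$ and then dividing by the norm.
This map commutes with $W$, and $f_L(\rho v)$ is a positive multiple of $f_L(v)$ for every $L\in\ARR$.
Thus $\rho$ preserves genericity, and the segments $[v,\rho v]$ lie in $X$.
Sliding along these segments and using (T1) and (T2), we get
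\[
T(\gamma)=T([x,\rho x])\;T(\rho\circ\gamma)\;T([y,\rho y])^{-1}
\]
for every path $\gamma$ in $X$ from $x$ to a point of $Wy$.
The two outer factors do not depend on $\gamma$, and $\rho\circ[x,wy]$ is a reparametrization of $\arc{\rho x}{w\rho y}$.
In particular,
\begin{equation}\label{chord}
T([a,wb])=T(\arc{a}{wb})\quad\text{for every generic pair $(a,b)\in S\times S$ and every $w\in W$.}
\end{equation}
It also follows that we only have to prove the following statement.
\begin{enumerate}
\item[($\ast$)] Let $(x,y)\in S\times S$ be generic and put $N=\sum_{w\in W}k\,T(\arc{x}{wy})$.
Then $T(\gamma)\in N$ for every path $\gamma$ in $X\cap S$ from $x$ to a point of $Wy$.
\end{enumerate}
We fix $x$, $y$ and $N$ as in ($\ast$) for the rest of the proof.

\subsection{One hyperplane}
Let $\ARR=\{L\}$ and $e=e_L$. Then $S$ is a circle contained in $X$.
For $j\in\Z$ put $\gamma_j(t)=\exp(it(\theta+2\pi j/e))\,x$, where $\theta\in\R$ is chosen so that
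$\gamma_0$ is homotopic to $\gamma$. Each $\gamma_j$ ends in $Wy$.
If $\sigma$ is the turn starting at $\gamma(1)$, then $\gamma_{j+1}$ is homotopic to $\gamma_j$ followed by $s_L^j\sigma$. Hence
\[
T(\gamma_j)=T(\gamma)\,T(\sigma)^j\qquad(j\in\Z).
\]
By genericity, none of the angles $\theta+2\pi j/e$ equals $\pm\pi$.
So $e$ consecutive ones lie in $(-\pi,\pi)$. For these $j$, the path $\gamma_j$ is a short arc and $T(\gamma_j)\in N$.
By (T3), any $e$ consecutive powers of $T(\sigma)$ span $k[T(\sigma)^{\pm1}]$, which contains $1$.
Therefore $T(\gamma)\in N$.

From now on we assume $|\ARR|\geq2$, so that $\dim_\R S\geq 3$.

\subsection{Small paths}
For $p\in S$, let $W_p$ be the stabilizer of $p$.
Choose a closed ball $D_p\subset V$ with center $p$ and radius $r_p\in(0,1)$
that meets only those $L\in\ARR$ which contain $p$.
Let $U_p$ be the intersection of $S$ with the interior of $D_p$.
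It is stable under $W_p$ and lies in an open hemisphere.

\begin{Lem}\label{local}
Let $\delta$ be a path in $X\cap U_p$ from $a$ to $b$, where $(a,b)$ is generic. Then
$T(\delta)\in\sum_{w\in W_p}k\,T(\arc{a}{wb})$.
\end{Lem}

\begin{proof}
The hyperplanes attached to $W_p$ are the $L\in\ARR$ containing $p$, with the same $e_L$.
There are fewer than $|\ARR|$ of them, because $0\ne p\in V_1$. Let $X_p\subset V$ be the complement of their union.

Let $\kappa\colon V\to D_p$ be the radial retraction with center $p$.
It commutes with $W_p$ and maps $X_p$ into $X_p\cap D_p\subset X$.
Along a turn for $W_p$ the distance to $p$ is constant, so $\kappa$ acts on that turn as a homothety with center $p$.
This homothety preserves each hyperplane through $p$ and carries the disc of the turn into $D_p$.
Thus $\kappa$ sends a turn around $L$ for $W_p$ to a turn around $L$ for $W$.
It follows that $\gamma\mapsto T(\kappa\circ\gamma)$ is a transport for $W_p$.

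The pair $(a,b)$ is generic for $W_p$, so we may apply the induction hypothesis to this transport and to $\delta$.
The path $\delta$ and the segments $[a,wb]$, $w\in W_p$, lie in $D_p$, where $\kappa$ is the identity.
Hence $T(\delta)\in\sum_{w\in W_p}k\,T([a,wb])$, and we conclude by \eqref{chord}.
\end{proof}

\subsection{Bad paths and their limits}
Let $\Omega$ be the space of all paths in $S$ from $x$ to a point of $Wy$, with the topology of uniform convergence.
These paths are allowed to meet the hyperplanes.

\begin{Def}
A path $\gamma\in\Omega$ is \emph{bad} if it lies in $X$ and $T(\gamma)\notin N$.
We denote by $\BAD$ the closure in $\Omega$ of the set of bad paths.
\end{Def}

Statement ($\ast$) says that $\BAD=\emptyset$.
If $\gamma\in\Omega$ lies in $X$, then all sufficiently close members of $\Omega$ have the same end point
and are linearly homotopic to $\gamma$ in $X$. This has two consequences.
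\begin{enumerate}
\item[(B1)] The set of bad paths is open in $\Omega$.
\item[(B2)] A member of $\BAD$ that lies in $X$ is bad.
\end{enumerate}

\begin{Lem}\label{minimum}
If $\gamma\in\BAD$ has finite length, then its constant speed reparametrization belongs to $\BAD$.
If $\BAD\ne\emptyset$, then $\len$ attains a finite minimum on $\BAD$.
\end{Lem}

\begin{proof}
Write $\gamma=\tilde\gamma\circ\phi$, where $\tilde\gamma$ has constant speed and
$\phi\colon[0,1]\to[0,1]$ is continuous, nondecreasing and onto.
For $0<\epsilon<1$, the map $\phi_\epsilon=(1-\epsilon)\phi+\epsilon\,\mathrm{id}$ is an increasing homeomorphism of $[0,1]$.
Such reparametrizations preserve badness, so $\gamma\circ\phi_\epsilon^{-1}\in\BAD$.
These paths converge to $\tilde\gamma$ as $\epsilon\to0$, whence $\tilde\gamma\in\BAD$.

Paths of finite length are dense in $\Omega$, so by (B1) a nonempty $\BAD$ contains one.
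Take a sequence of constant speed paths in $\BAD$ whose lengths tend to the infimum.
It is uniformly Lipschitz, so a subsequence converges by the Arzel\`a-Ascoli theorem.
The limit lies in $\BAD$, and it realizes the infimum because length is lower semicontinuous.
\end{proof}

Let $\gamma\in\Omega$, $0\leq\alpha<\beta\leq1$ and $p\in S$, and assume $\gamma([\alpha,\beta])\subset U_p$.
For $w\in W_p$, define $\gamma^w\in\Omega$ to be
\[
\gamma\ \text{ on }[0,\alpha],\qquad
\arc{\gamma(\alpha)}{w\gamma(\beta)}\ \text{ on }[\alpha,\beta],\qquad
w\gamma\ \text{ on }[\beta,1].
\]
If moreover $p\in\gamma([\alpha,\beta])$, then $\len(\gamma^w)\leq\len(\gamma)$. Indeed, $wp=p$ gives
\begin{equation}\label{triangle}
\begin{split}
d(\gamma(\alpha),w\gamma(\beta))&\leq d(\gamma(\alpha),p)+d(p,w\gamma(\beta))\\
&=d(\gamma(\alpha),p)+d(p,\gamma(\beta))\leq\len(\gamma|_{[\alpha,\beta]}).
\end{split}
\end{equation}

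\begin{Lem}\label{straighten}
If $\gamma\in\BAD$ and $\gamma([\alpha,\beta])\subset U_p$, then $\gamma^w\in\BAD$ for some $w\in W_p$.
\end{Lem}

\begin{proof}
Take bad paths $\gamma_m$ converging to $\gamma$. Since $U_p$ is open, we may assume $\gamma_m([\alpha,\beta])\subset U_p$.
We may also assume that $(\gamma_m(\alpha),\gamma_m(\beta))$ is generic.
This is automatic if $[\alpha,\beta]=[0,1]$. Otherwise one of $\alpha,\beta$ lies in $(0,1)$,
and by (G2) and (B1) an arbitrarily small change of $\gamma_m$ near that time achieves it.

The paths $\gamma_m^w$ then lie in $X$ by (G1). Apply Lemma~\ref{local} to $\gamma_m|_{[\alpha,\beta]}$.
Multiply the result on the left by $T(\gamma_m|_{[0,\alpha]})$ and on the right by
$T(\gamma_m|_{[\beta,1]})$, which equals $T(w\gamma_m|_{[\beta,1]})$ for every $w$. We obtain
\[
T(\gamma_m)\in\sum_{w\in W_p}k\,T(\gamma_m^w).
\]
As $T(\gamma_m)\notin N$, one of the paths $\gamma_m^w$ is bad.
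Since $W_p$ is finite, the same $w$ works for infinitely many $m$.
For this $w$ we have $\gamma_m^w\to\gamma^w$, so $\gamma^w\in\BAD$.
\end{proof}

\subsection{Proof of Proposition \ref{span}}
Suppose that $\BAD\ne\emptyset$. Call a member of $\BAD$ \emph{minimal} if it has the least possible length.
Minimal paths exist by Lemma~\ref{minimum}.

\medskip

\noindent{\bf Step 1.} \emph{Some minimal path is a product of finitely many short arcs.}

Let $\gamma$ be minimal. We can divide $[0,1]$ into finitely many closed intervals $I$,
each satisfying $\gamma(I)\subset U_p$ for some $p\in\gamma(I)$.
Otherwise, repeated bisection would give nested intervals which admit no such division and shrink to a point $\tau$.
This is impossible, because every small interval containing $\tau$ is mapped into $U_{\gamma(\tau)}$.

Apply Lemma~\ref{straighten} to these intervals one at a time, from the last to the first.
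Each application replaces one piece by a short arc, keeps the earlier pieces, and moves the later ones by an isometry.
By \eqref{triangle} the length does not increase, so the resulting path is minimal.

\medskip

\noindent{\bf Step 2.} \emph{Some minimal path runs along a great circle at constant speed.}

Consider the minimal paths of Step 1, reparametrized at constant speed by Lemma~\ref{minimum}.
A \emph{corner} of such a path is a time in $(0,1)$ at which the left and right velocities differ.
Among these paths choose $\gamma$ with the fewest corners.

Suppose that $\tau$ is a corner, and put $p=\gamma(\tau)$.
Choose $\alpha<\tau<\beta$ so that $\gamma([\alpha,\beta])\subset U_p$ and $\tau$ is the only corner in $[\alpha,\beta]$.
On this interval, $\gamma$ is $\arc{\gamma(\alpha)}{p}$ followed by $\arc{p}{\gamma(\beta)}$.
By Lemma~\ref{straighten} there is $w\in W_p$ with $\gamma^w\in\BAD$.
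Since $\gamma$ is minimal, equality holds throughout \eqref{triangle}.
By the uniqueness of shortest paths, $\arc{\gamma(\alpha)}{w\gamma(\beta)}$ is therefore
$\arc{\gamma(\alpha)}{p}$ followed by $w\arc{p}{\gamma(\beta)}$.
So $\gamma^w$ agrees with $\gamma$ on $[0,\tau]$ and with $w\gamma$ on $[\tau,1]$, and it has no corner at $\tau$.
It is minimal and has one corner fewer than $\gamma$, contrary to our choice. Hence $\gamma$ has no corners.

\medskip

\noindent{\bf Step 3.} \emph{A contradiction.}

Let $\gamma$ be as in Step 2, with end point $wy$.
By genericity, $x$ and $wy$ are linearly independent over $\R$.
So the great circle carrying $\gamma$ lies in $\R x+\R wy$, and hence in $X$ by (G1).
By (B2), $\gamma$ is bad. In particular $\gamma\ne\arc{x}{wy}$, and so $\len(\gamma)>\pi$.

Thus $\gamma$ begins with a great half circle from $x$ to $-x$ and continues beyond $-x$.
As $\dim_\R S\geq2$, there are other great half circles from $x$ to $-x$ arbitrarily close to this one.
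Substituting one of them gives a path with the same length and with a corner at $-x$.
Cutting off this corner by a very small short arc gives a strictly shorter path.
By (B1), it is still bad if both changes are small enough. This contradicts the minimality of $\gamma$.

\medskip

Therefore $\BAD=\emptyset$. This proves ($\ast$) and completes the induction. \qed

\subsection{An example}
Let $W$ be the symmetric group acting on $\C^3$, and regard a point of $X$ as three distinct points of the plane.
Let $x$ consist of the cube roots of unity, and let $y=\exp(-i\epsilon)x$ for a small $\epsilon>0$.
Take $\bar x$ as the base point and close up each path by the small rotation from $\bar y$ to $\bar x$.
The six segments give the trivial braid, the positive half twists along the three sides of the triangle,
and the rotations by $\pm2\pi/3$. In suitable generators with $sts=tst$, these are
\[
1,\quad s,\quad t,\quad sts^{-1},\quad st,\quad t^{-1}s^{-1}.
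\]
They are related to the standard basis $1,s,t,st,ts,sts$ of the Iwahori-Hecke algebra
by a matrix that is triangular with respect to length and has units on the diagonal,
in agreement with Theorem~\ref{general}.

\end{document}
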